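\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}

\title{Groups of exponential growth with the slowest heat kernel decay
virtually surject onto $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a group of exponential growth, the return probability of a symmetric random walk is at most $\exp(-cn^{1/3})$, by a theorem of Varopoulos. We prove that if this rate is attained, even along a subsequence of times, then a subgroup of finite index maps onto $\Z$. In particular, no simple, torsion or just infinite group of exponential growth attains it. More generally, if $\mu^{(2n)}(\id)\ge\exp(-Cn^{1/3})$ infinitely often, then every finitely generated subgroup of exponential growth has infinite image in a virtually solvable quotient. Examples show that the constant $C$ cannot be replaced by any function tending to infinity.
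\end{abstract}

\section{Introduction}

Let $G$ be an infinite group generated by a finite symmetric set $S$ that contains the identity. We write $|g|$ for the word length, $B(r)=\{g:|g|\le r\}$ for the ball and $V(r)=|B(r)|$ for its volume. A probability measure $\mu$ on $G$ is \emph{admissible} if it is symmetric and its support generates $G$; no moment condition is imposed. The $\mu$-random walk is back at the identity after $2n$ steps with probability $\mu^{(2n)}(\id)$, where $\mu^{(2n)}$ is the convolution power. The group $G$ is \emph{virtually indicable} if some subgroup of finite index maps onto $\Z$.

If $G$ has exponential growth and $\mu$ is admissible, then by Varopoulos \cite{Var} there is $c>0$ such that
\[
\mu^{(2n)}(\id)\le\exp(-cn^{1/3})\quad\text{for all }n.
\]
This rate is attained by polycyclic groups of exponential growth \cite{Ale}, by the lamplighter group $\Z_2\wr\Z$ \cite{PSC02}, and by many other groups close to solvable ones \cite{PSC03,Tes}. In these examples the matching lower bound is derived from the algebraic structure. The purpose of this paper is to go in the opposite direction. We assume only that for some admissible $\mu$ and some constant $C$,
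\begin{equation}\label{slow}
\mu^{(2n)}(\id)\ge\exp(-Cn^{1/3})\quad\text{for infinitely many }n.
\end{equation}

\begin{theorem}\label{main}
Suppose $G$ has exponential growth and satisfies \eqref{slow}. Then $G$ is virtually indicable.
\end{theorem}

A virtually indicable group has an infinite virtually abelian quotient. So the bound of Varopoulos can be improved on several large classes of groups. Recall that an infinite group is \emph{just infinite} if all its proper quotients are finite.

\begin{corollary}\label{simple}
Suppose $G$ has exponential growth and is simple, torsion or just infinite. Then for every admissible $\mu$,
\[
\lim_{n\to\infty}n^{-1/3}\log\mu^{(2n)}(\id)=-\infty .
\]
\end{corollary}

Exponential growth is a quasi-isometry invariant, and by Pittet and Saloff-Coste \cite{PSC00} so is the decay rate of simple random walk. This gives a second consequence of Theorem \ref{main}.

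\begin{corollary}\label{qi}
Suppose $G$ has exponential growth and simple random walk on $G$ satisfies $\mu^{(2n)}(\id)\ge\exp(-Cn^{1/3})$ for all $n$. Then every finitely generated group quasi-isometric to $G$ is virtually indicable.
\end{corollary}

In fact, under \eqref{slow}, virtually solvable quotients account for all the exponential growth in $G$. For a finite set $T\subset G$ containing $\id$, let
\[
v(T)=\lim_{j\to\infty}\frac1j\log|T^j|
\]
be its growth rate. The limit exists by submultiplicativity.

\begin{theorem}\label{structure}
Suppose $G$ satisfies \eqref{slow}. For every $\epsilon>0$ there is a normal subgroup $N$ such that $G/N$ is virtually solvable and
\[
v\big(N\cap B(L)\big)\le\epsilon L\quad\text{for all integers }L\ge1 .
\]
Consequently, every finitely generated subgroup of $G$ of exponential growth has infinite image in some virtually solvable quotient of $G$.
\end{theorem}

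The proofs go through Dirichlet eigenvalues. For an admissible $\mu$, put
\[
\mathcal E_\mu(f)=\frac12\sum_{x,y\in G}\big(f(xy)-f(x)\big)^2\mu(y).
\]
Let $\nu$ be the uniform measure on $S$. For a finite nonempty set $U\subset G$, define $r(U)\ge1$ by
\[
r(U)^{-2}=\min\big\{\mathcal E_\nu(f):\ \operatorname{supp}f\subset U,\ \|f\|=1\big\},
\]
where $\|\cdot\|$ is the norm of $\ell^2(G)$. The bound of Varopoulos follows from the Faber--Krahn inequality of Coulhon and Saloff-Coste \cite{CSC}, a weak form of which reads
\begin{equation}\label{FK}
V\big(Kr(U)\big)\le|U|^2\quad\text{for }0<K<|S|^{-1/2}.
\end{equation}
On $\Z_2\wr\Z$ there are sets with $r(U)\to\infty$ and $\log|U|=O(r(U))$. So in general $K$ cannot be taken large, whatever fixed power of $|U|$ is used. We show that this happens only on virtually indicable groups.

\begin{theorem}\label{faber}
Suppose $G$ is not virtually indicable. For every $K\ge1$ there is $r_0$ such that
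\[
V\big(Kr(U)\big)\le|U|^5
\]
for every finite nonempty set $U\subset G$ with $r(U)\ge r_0$.
\end{theorem}

\begin{corollary}\label{stretched}
Suppose $G$ is not virtually indicable, and $V(r)\ge\exp(cr^\alpha)$ for some $c>0$, some $\alpha\in(0,1]$ and all $r\ge1$. Then for every admissible $\mu$,
\[
\lim_{n\to\infty}n^{-\frac{\alpha}{\alpha+2}}\log\mu^{(2n)}(\id)=-\infty .
\]
\end{corollary}

Theorem \ref{main} is the case $\alpha=1$. Theorems \ref{structure} and \ref{faber} are both deduced from Theorem \ref{general}. In Section \ref{sec:sharp} we show that assumption \eqref{slow} cannot be weakened in Theorem \ref{main}.

\begin{proposition}\label{sharp}
Let $\omega(n)\to\infty$. There is a finitely generated group of exponential growth that is not virtually indicable, with a finitely supported admissible measure $\mu$ such that
\[
\mu^{(2n)}(\id)\ge\exp\big(-\omega(n)n^{1/3}\big)\quad\text{for infinitely many }n.
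\]
\end{proposition}

We do not know whether the growth assumption in Theorem \ref{main} can be dropped. Every group with $V(r)\le\exp(C\sqrt r)$ satisfies \eqref{slow}, see \cite{CGP}. Dropping the assumption would therefore prove Grigorchuk's gap conjecture \cite{Gri14} for just infinite groups. We also do not know whether one can take $\epsilon=0$ in Theorem \ref{structure}.

\subsubsection*{Related works}

Peres and Zheng \cite{PZ} turned lower bounds on the return probability into upper bounds on entropy. They take a set $U$ with small Dirichlet eigenvalue and show that the walk tends to stay in $U^{-1}U$. For groups with $\mu^{(2n)}(\id)\ge\exp(-Cn^{1/3})$ they proved the Liouville property for all symmetric measures of finite first moment. They also observed that the examples known at the time all belonged to Tessera's class of geometrically elementary solvable groups \cite{Tes}. We start from the same sets $U$ and $U^{-1}U$.

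The closest earlier results concern Shalom's property $H_{\mathrm{FD}}$, which implies virtual indicability for infinite amenable groups \cite{Sha}. Erschler and Ozawa \cite{EO} derived $H_{\mathrm{FD}}$ from small ball estimates for the random walk; see also Erschler and Zheng \cite{EZ}. Their criteria apply when $r(U)\to\infty$ along sets $U$ contained in balls of radius $O(r(U))$. Assumption \eqref{slow} controls only the cardinality of $U$, and gives no comparable bound on its diameter. As far as we are aware, it was not known whether a simple or torsion group of exponential growth can satisfy \eqref{slow}.

For polynomial decay, the structure of $G$ is given by Gromov's theorem \cite{Gro}. Shalom and Tao \cite{ST} extended that theorem to slightly superpolynomial growth, and Blachar \cite{Bla} proved a version for small entropy doubling. Recent progress on the gap conjecture for residually finite groups is in \cite{EMST}.

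Several ingredients of our proof come from elsewhere. Running the random walk on the tensor square of a representation is the main device of Ozawa's proof of Gromov's theorem \cite{Oza} and of \cite{EO}. Approximate finite dimensional representations were used in \cite{ST}. The counting of paths in Lemma \ref{count} is modelled on proofs of the Balog--Szemer\'edi--Gowers theorem \cite{Gow}, and the pigeonhole argument in Lemma \ref{pigeon} on Sanders \cite{San}.

They are combined as follows. From translates of the ground state of $U$ we build an operator $R$ that almost commutes with $G$ (Section \ref{sec:heat}). The elements that almost \emph{fix} the range of $R$ have few products (Section \ref{sec:count}). The difference between commuting and fixing is measured by an approximate representation of bounded dimension, and this representation yields the virtually solvable quotient (Section \ref{sec:quot}).

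\section{The spectral profile}\label{sec:profile}

Let $\pi$ be the right regular representation of $G$ on the real Hilbert space $\ell^2(G)$, so that $\pi(g)f(x)=f(xg)$. With $P_\mu=\sum_g\mu(g)\pi(g)$ we have
\begin{equation}\label{form}
\mathcal E_\mu(f)=\langle(I-P_\mu)f,f\rangle=\frac12\sum_g\mu(g)\|\pi(g)f-f\|^2 .
\end{equation}
The next lemma is a standard consequence of slow decay; compare \cite[Lemma 2.1]{PZ}. We give a proof because we need it at a single time $n$.

\begin{lemma}\label{set}
Let $\mu$ be admissible. There is a constant $C_\mu$ such that if $n\ge1$ and $\mu^{(2n)}(\id)\ge e^{-\gamma}$, then some finite nonempty set $U$ satisfies
\[
|U|\le16e^{\gamma},\qquad r(U)^2\ge\frac{n}{C_\mu\gamma}.
\]
\end{lemma}

\begin{proof}
Let $a_j=\mu^{(2j)}(\id)=\|P_\mu^j\delta_{\id}\|^2$. This sequence is log-convex and $a_0=1$, so $a_{n+1}/a_n\ge a_n^{1/n}\ge1-\gamma/n$. Put $p=\mu^{(n)}+\mu^{(n+1)}$. Then $\sum_xp(x)=2$ and $\|p\|^2\ge a_n$. Since $(1-t)(1+t)^2\le2(1-t^2)$ on $[-1,1]$, the spectral theorem gives
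\[
\mathcal E_\mu(p)\le2(a_n-a_{n+1})\le2\gamma a_n/n .
\]
Let $f=(p-a_n/8)_+$ and let $U$ be its support. Then $|U|\le16/a_n$ and $\mathcal E_\mu(f)\le\mathcal E_\mu(p)$. From $f^2\ge p^2-a_np/4$ we get $\|f\|^2\ge a_n/2$. Hence $\mathcal E_\mu(f)\le4\gamma\|f\|^2/n$. Finally, each $s\in S$ is a product of elements of the support of $\mu$, so by \eqref{form} the form $\mathcal E_\nu$ is at most a constant multiple of $\mathcal E_\mu$.
\end{proof}

From here to the end of Section \ref{sec:count} we fix a finite nonempty set $U$, and write $r=r(U)$ and $P=P_\nu$. By the Perron--Frobenius theorem there is a unit vector $f\ge0$, supported in $U$, such that $Pf=(1-r^{-2})f$ on $U$. We call $f$ the ground state. Since $Pf\ge(1-r^{-2})f$ at every point of $G$,
\begin{equation}\label{ground}
e^{t(P-I)}f\ge e^{-t/r^2}f\quad\text{pointwise, for all }t\ge0 .
\end{equation}
For $g\in G$ and $0<c<1$, define
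\[
\xi_g=\pi(g)f,\qquad\phi(g)=\langle\xi_g,f\rangle,\qquad A(c)=\{g:\phi(g)\ge c\}.
\]
Then $0\le\phi\le1$ and $\langle\xi_g,\xi_h\rangle=\phi(g^{-1}h)$. If $\phi(g)>0$, then $x$ and $xg$ both lie in $U$ for some $x$. Therefore
\begin{equation}\label{Ac}
\id\in A(c)\subset U^{-1}U .
\end{equation}
By \eqref{form}, $2-2\phi(g)=\|\xi_g-f\|^2\le2|S||g|^2/r^2$, which proves \eqref{FK}. In particular $|U|\to\infty$ as $r(U)\to\infty$.

\section{Smoothing by the heat flow}\label{sec:heat}

In this section we average the projections onto the vectors $\xi_y$ so as to obtain an operator that almost commutes with $\pi$. The rate of commutation must not depend on $c$.

We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, $[X,Y]=XY-YX$ for operators, and $\xi\otimes\xi$ for the operator $\eta\mapsto\langle\eta,\xi\rangle\xi$. To a probability measure $q$ on $G$ we associate
\[
\Theta=\sum_yq(y)\,\xi_y\otimes\xi_y,\qquad R=\Theta^{3/2},\qquad R_\tau=(R-\tau)_+\quad(\tau\ge0).
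\]
The eigenvalues $\theta_i$ of $\Theta$ are nonnegative and sum to $1$. Hence $\|R\|_2\le1$, and for $\tau>0$,
\begin{equation}\label{trunc}
\operatorname{rank}R_\tau\le\tau^{-2/3},\qquad\|R-R_\tau\|_2\le\tau^{2/3}.
\end{equation}
The second bound holds because $\min(\theta_i^{3/2},\tau)^2\le\theta_i\tau^{4/3}$.

\begin{lemma}\label{smooth}
For every $c\in(0,1)$ there is a probability measure $q$ on $G$ such that
\begin{equation}\label{q}
\max_yq(y)\le\frac1{|A(c)|},\qquad\|R\|_2\ge c^6,
\end{equation}
and, for all $g\in G$ and $\tau\ge0$,
\begin{equation}\label{comm}
\big\|[\pi(g),R_\tau]\big\|_2\le\frac{3\sqrt{|S|}\,|g|}{r}\,\|R\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be uniform on $A(c)$. Let $(W_t)$ be an independent random walk in continuous time, started at $\id$, with jump rate $1$ and step law $\nu$. Let $q_t$ be the law of $W_tY$ and $\Theta_t$ the associated operator. Each $q_t$ satisfies the first bound in \eqref{q}. The map $t\mapsto\Theta_t$ is smooth in trace norm, and
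\[
\frac{d}{dt}\Theta_t=\frac1{|S|}\sum_{s\in S}\pi(s)\Theta_t\pi(s)^{-1}-\Theta_t .
\]
By Jensen's inequality, \eqref{ground} and the positivity of $\xi_Y$,
\[
\langle\Theta_tf,f\rangle=\E\,\phi(W_tY)^2\ge\Big(\E\big\langle\xi_Y,e^{t(P-I)}f\big\rangle\Big)^2\ge c^2e^{-2t/r^2}.
\]
Let $t_1=r^2\log(1/c)$. It follows that $c^{12}\le\tr\Theta_t^3\le1$ for $0\le t\le t_1$. By the mean value theorem applied to $\log\tr\Theta_t^3$, there is $t\in(0,t_1)$ with
\begin{equation}\label{mvt}
-\frac{d}{dt}\tr\Theta_t^3\le\frac{12}{r^2}\tr\Theta_t^3 .
\end{equation}
Take $q=q_t$. Since $\|R\|_2^2=\tr\Theta^3$, the second bound in \eqref{q} holds.

Let $(e_i)$ be an orthonormal basis of $\ell^2(G)$ with $\Theta e_i=\theta_ie_i$, and put
\[
p_{ij}=\frac1{|S|}\sum_{s\in S}\langle\pi(s)e_j,e_i\rangle^2 .
\]
The matrix $(p_{ij})$ is symmetric and its rows sum to $1$. Therefore
\[
-\frac{d}{dt}\tr\Theta_t^3=3\sum_{i,j}p_{ij}\,\theta_i^2(\theta_i-\theta_j)
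=\frac32\sum_{i,j}p_{ij}(\theta_i^2-\theta_j^2)(\theta_i-\theta_j).
\]
For $a,b\ge0$, the Cauchy--Schwarz inequality gives
\[
(a^{3/2}-b^{3/2})^2=\frac94\Big(\int_b^a\sqrt x\,dx\Big)^2\le\frac98(a^2-b^2)(a-b).
\]
The function $x\mapsto(x-\tau)_+$ is $1$-Lipschitz. Using \eqref{mvt}, we obtain
\[
\frac1{|S|}\sum_{s\in S}\big\|[\pi(s),R_\tau]\big\|_2^2
\le\sum_{i,j}p_{ij}\big(\theta_i^{3/2}-\theta_j^{3/2}\big)^2\le\frac9{r^2}\|R\|_2^2 .
\]
This proves \eqref{comm} for $g\in S$. The left side of \eqref{comm} is subadditive in $g$, so the general case follows.
\end{proof}

\section{Upper bounds on product sets}\label{sec:count}

In this section we bound the number of products of elements that almost fix the range of $R$. Given $q$ and an integer $m\ge1$, let
\[
Z=Z(q,m)=\Big\{z\in G:\ \|\pi(z)R-R\|_2\le\frac{\|R\|_2}{6\sqrt m}\Big\}.
\]

\begin{lemma}\label{count}
For $c\in(0,1)$ and $m\ge1$ there are constants $c'\in(0,c)$ and $M$, depending only on $c$ and $m$, such that if $q$ satisfies \eqref{q}, then
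\[
|Z^m|\le M\,|A(c)|\left(\frac{|A(c')|}{|A(c)|}\right)^{3m}.
\]
\end{lemma}

\begin{proof}
Let $\delta=c^6/2$ and $u_y=\Theta\xi_y$ for $y\in G$. At most $16/\delta$ eigenvalues of $\Theta$ exceed $\delta/16$. So all the $u_y$ lie within $\delta/16$ of the unit ball of a subspace of dimension at most $16/\delta$, and they are covered by at most
\[
J=(1+32/\delta)^{16/\delta}
\]
balls of radius $\delta/8$. Partition $G$ into at most $J$ nonempty cells such that $\|u_y-u_{y'}\|\le\delta/4$ whenever $y,y'$ are in the same cell. Fix a base point in each cell.

Let $z_1,\dots,z_m\in Z$. We first find a cell $\mathcal C$ such that
\begin{equation}\label{cell}
q(\mathcal C)\ge\frac{\delta^2}{J},\qquad
\langle u_y,\pi(z_i)u_{y'}\rangle\ge\frac{\delta^2}{6}\quad\text{for all }y,y'\in\mathcal C\text{ and }1\le i\le m .
\end{equation}
For any bounded operator $X$ we have $\sum_yq(y)\|Xu_y\|^2=\tr(X\Theta^3X^*)=\|XR\|_2^2$. Hence the function
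\[
F(y)=\|u_y\|^2-16\sum_{i=1}^m\|\pi(z_i)u_y-u_y\|^2
\]
has $q$-mean at least $(1-\frac{16}{36})\|R\|_2^2\ge2\delta^2$. Since $F\le1$, the set $\{F\ge\delta^2\}$ has measure at least $\delta^2$. So some cell $\mathcal C$ with $q(\mathcal C)\ge\delta^2/J$ contains a point $x$ of this set. The vector $u=u_x$ satisfies $\|u\|\ge\delta$ and $\|\pi(z_i)u-u\|\le\|u\|/4$ for every $i$. For $y,y'\in\mathcal C$, both $u_y$ and $u_{y'}$ are within $\|u\|/4$ of $u$. Thus
\begin{align*}
\langle u_y,\pi(z_i)u_{y'}\rangle
&=\langle u,\pi(z_i)u\rangle+\langle u_y-u,\pi(z_i)u_{y'}\rangle+\langle u,\pi(z_i)(u_{y'}-u)\rangle\\
&\ge\Big(\frac34-\frac5{16}-\frac14\Big)\|u\|^2\ge\frac{\delta^2}6,
\end{align*}
which is \eqref{cell}.

Next we write a conjugate of $z=z_1\cdots z_m$ in many ways as a product of $3m$ elements of $A(c')$. Let $y_*$ be the base point of $\mathcal C$. Put $y_0=y_{3m}=y_*$, and let $y_1,\dots,y_{3m-1}$ be independent with law $q$. For $1\le i\le m$, define
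\[
a_{3i-2}=y_{3i-3}^{-1}\,y_{3i-2},\qquad
a_{3i-1}=y_{3i-2}^{-1}\,z_i\,y_{3i-1},\qquad
a_{3i}=y_{3i-1}^{-1}\,y_{3i}.
\]
Then $a_1\cdots a_{3m}=y_*^{-1}zy_*$. Expanding $\Theta$ gives
\[
\langle u_y,\pi(z_i)u_{y'}\rangle=\sum_{x,x'}q(x)q(x')\,\phi(y^{-1}x)\,\phi(x^{-1}z_ix')\,\phi(x'^{-1}y')\ge0
\]
for all $y,y'\in G$. We integrate out the $y_j$ with $j$ not divisible by $3$, and then restrict the remaining ones to $\mathcal C$. By \eqref{cell},
\[
\E\prod_{j=1}^{3m}\phi(a_j)=\E\prod_{i=1}^m\big\langle u_{y_{3i-3}},\pi(z_i)u_{y_{3i}}\big\rangle
\ge\Big(\frac{\delta^4}{6J}\Big)^m .
\]
Define $c'=\frac12(\delta^4/6J)^m$. The product $\prod_j\phi(a_j)$ is at most $1$, and it is less than $c'$ unless every $a_j$ lies in $A(c')$. So with probability at least $c'$, all the $a_j$ lie in $A(c')$.

For fixed $z_1,\dots,z_m$ and $y_*$, the tuple $(a_j)$ determines the tuple $(y_j)$. By \eqref{q}, each tuple has probability at most $|A(c)|^{-(3m-1)}$. Hence at least $c'|A(c)|^{3m-1}$ tuples in $A(c')^{3m}$ have product $y_*^{-1}zy_*$.

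Now choose one factorization for each $z\in Z^m$, and with it a cell. Distinct elements $z$ with the same cell give disjoint sets of tuples, so at most $|A(c')|^{3m}/(c'|A(c)|^{3m-1})$ of them share a cell. The lemma follows with $M=J/c'$.
\end{proof}

Since all the sets $A(c)$ lie in $U^{-1}U$, we can choose $c$ so that the ratio in Lemma \ref{count} is small.

\begin{lemma}\label{pigeon}
For every $m\ge1$ there are a finite set $\mathcal F_m\subset(0,1)$ and a constant $M_m$, both independent of $U$, with the following property. For some $c\in\mathcal F_m$ there is a probability measure $q$ satisfying \eqref{q}, \eqref{comm} and
\[
|Z(q,m)^m|\le M_m|U|^3 .
\]
\end{lemma}

\begin{proof}
Let $c_0=1/2$, and let $c_{j+1}$ be the constant $c'$ of Lemma \ref{count} for $c=c_j$. Put $\mathcal F_m=\{c_0,\dots,c_{6m-1}\}$, and let $M_m$ be the largest of the corresponding constants $M$. By \eqref{Ac},
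\[
\prod_{j=0}^{6m-1}\frac{|A(c_{j+1})|}{|A(c_j)|}\le|U|^2 ,
\]
so one of the factors is at most $|U|^{1/(3m)}$. Apply Lemmas \ref{smooth} and \ref{count} with that $c_j$, and use $|A(c_j)|\le|U|^2$.
\end{proof}

\section{Virtually solvable quotients}\label{sec:quot}

In this section we prove Theorems \ref{main}, \ref{structure} and \ref{faber} and Corollary \ref{stretched}. We use two classical facts. By Kesten's criterion \cite{Kes}, $G$ is amenable if $r(U)$ is unbounded. By the Tits alternative \cite{Tit}, a finitely generated amenable group that is linear over a field is virtually solvable.

The first lemma turns almost invariant subspaces of bounded dimension into a quotient of $G$. Its point is that a leakage of order $1/r$ produces a defect of order only $1/r^2$.

\begin{lemma}\label{rep}
Suppose $G$ is amenable and $r_k\to\infty$. Let $\Pi_k$ be orthogonal projections on $\ell^2(G)$, all of the same finite rank $D\ge1$. Suppose that for each $g\in G$, in operator norm,
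\[
\|(I-\Pi_k)\pi(g)\Pi_k\|=O(1/r_k).
\]
Then
\[
N=\big\{g\in G:\ \|\Pi_k\pi(g)\Pi_k-\Pi_k\|=o(1/r_k)\big\}
\]
is a normal subgroup, and $G/N$ is virtually solvable.
\end{lemma}

\begin{proof}
Let $\sigma_k(g)$ be the $D\times D$ matrix of $\Pi_k\pi(g)\Pi_k$ in an orthonormal basis of the range of $\Pi_k$. For fixed $g,h\in G$, the hypothesis for $g^{-1}$ and $h$ gives
\[
\|\sigma_k(gh)-\sigma_k(g)\sigma_k(h)\|=\|\Pi_k\pi(g)(I-\Pi_k)\pi(h)\Pi_k\|=O(1/r_k^2).
\]
Let $\mathcal A$ be the commutative ring of bounded real sequences modulo the ideal of sequences that are $o(1/r_k)$. Then $g\mapsto(\sigma_k(g))_k$ is a homomorphism $\sigma:G\to GL_D(\mathcal A)$ with kernel $N$.

The entries of the matrices $\sigma(s)$, $s\in S$, generate a Noetherian subring $\mathcal A_0$, and $\sigma(G)\subset GL_D(\mathcal A_0)$. The nilradical $\mathfrak n$ of $\mathcal A_0$ is nilpotent, and it is an intersection of finitely many prime ideals. Hence the kernel of $GL_D(\mathcal A_0)\to GL_D(\mathcal A_0/\mathfrak n)$ is a nilpotent group, and $\mathcal A_0/\mathfrak n$ embeds in a finite product of fields. The image of $G$ over each of these fields is virtually solvable by the Tits alternative. So $\sigma(G)$ is virtually solvable.
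\end{proof}

\begin{theorem}\label{general}
Let $U_k$ be finite nonempty subsets of $G$ with $r_k=r(U_k)\to\infty$, and let $K\ge1$. After passing to a subsequence, there is a normal subgroup $N$ such that $G/N$ is virtually solvable and, for each integer $L\ge1$,
\[
\Big|\big(N\cap B(L)\big)^{\lfloor Kr_k/L\rfloor}\Big|\le|U_k|^4\quad\text{for all large }k .
\]
\end{theorem}

\begin{proof}
Let $m=\lceil10^4K^2|S|\rceil$ and apply Lemma \ref{pigeon} to each $U_k$. Passing to a subsequence, we may assume that $c\in\mathcal F_m$ does not depend on $k$. Denote the resulting operators by $R_k$ and the resulting sets by $Z_k$.

We first truncate $R_k$ at a gap in its spectrum. Define $\tau>0$ by $\tau^{2/3}=c^6/(24\sqrt m)$, and let $D_0=\lfloor(\tau/2)^{-2/3}\rfloor$. By \eqref{trunc}, at most $D_0$ eigenvalues of $R_k$ exceed $\tau/2$. Divide $(\tau/2,\tau]$ into $D_0+1$ half-open intervals of equal length $\beta$. One of them, say $(\tau_k,\tau_k+\beta]$, contains no eigenvalue. Put $Q_k=(R_k-\tau_k)_+$. This operator has rank at most $D_0$, and its nonzero eigenvalues exceed $\beta$. By \eqref{trunc} and \eqref{q},
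\begin{equation}\label{RQ}
\|R_k-Q_k\|_2\le\frac{\|R_k\|_2}{24\sqrt m}.
\end{equation}
In particular $Q_k\ne0$. Pass to a subsequence on which the rank of $Q_k$ is constant, and let $\Pi_k$ be the projection onto its range.

Since $(I-\Pi_k)Q_k=0$, we have $(I-\Pi_k)\pi(g)Q_k=(I-\Pi_k)[\pi(g),Q_k]$. So \eqref{comm} gives
\begin{equation}\label{leak}
\|(I-\Pi_k)\pi(g)Q_k\|_2\le\frac{3\sqrt{|S|}\,|g|}{r_k}\,\|R_k\|_2 .
\end{equation}
On the range of $\Pi_k$, the operator $Q_k$ has an inverse of norm at most $1/\beta$. Hence $\|(I-\Pi_k)\pi(g)\Pi_k\|=O(1/r_k)$ for each $g$. The group $G$ is amenable, so Lemma \ref{rep} applies. Let $N$ be the subgroup it provides.

Fix $L$ and let $T=N\cap B(L)$, a finite set containing $\id$. For $g\in T$, write
\[
\pi(g)Q_k-Q_k=(I-\Pi_k)\pi(g)Q_k+(\Pi_k\pi(g)\Pi_k-\Pi_k)Q_k .
\]
The first term is bounded by \eqref{leak}. By the definition of $N$, the second has Hilbert--Schmidt norm $o(1/r_k)\|R_k\|_2$. So for all large $k$,
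\[
\|\pi(g)Q_k-Q_k\|_2\le\frac{4\sqrt{|S|}\,L}{r_k}\,\|R_k\|_2\quad\text{for all }g\in T .
\]
The left side is subadditive in $g$. Let $j=\lceil Kr_k/(mL)\rceil$, which is at most $2Kr_k/(mL)$ for large $k$. Then for $z\in T^j$, by the choice of $m$,
\[
\|\pi(z)Q_k-Q_k\|_2\le\frac{8K\sqrt{|S|}}{m}\,\|R_k\|_2\le\frac{\|R_k\|_2}{12\sqrt m}.
\]
Together with \eqref{RQ}, this gives $\|\pi(z)R_k-R_k\|_2\le\|R_k\|_2/(6\sqrt m)$. Thus $T^j\subset Z_k$, and
\[
\big|T^{\lfloor Kr_k/L\rfloor}\big|\le|T^{jm}|\le|Z_k^m|\le M_m|U_k|^3 .
\]
Since $|U_k|\to\infty$, the theorem follows.
\end{proof}

To apply Theorem \ref{general}, we compare a subgroup with its intersection with $N$.

\begin{lemma}\label{index}
Let $T\subset B(L)$ be a symmetric set containing $\id$, and let $N$ be a normal subgroup of $G$ such that $\langle T\rangle$ has finite image in $G/N$. Then there is $i\ge1$ such that
\[
T^{2ij}\subset\big(N\cap B(4iL)\big)^j\,T^i\quad\text{for all }j\ge1 .
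\]
\end{lemma}

\begin{proof}
Choose $i$ so that $T^i$ maps onto the image of $\langle T\rangle$. Let $g=g_1\cdots g_j$ with $g_l\in T^{2i}$. Put $h_0=\id$, and pick $h_l\in T^i$ with the same image as $g_1\cdots g_l$. The elements $h_{l-1}g_lh_l^{-1}$ lie in $N\cap T^{4i}$, and their product is $gh_j^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
By \eqref{slow} and Lemma \ref{set}, there are a constant $C_1$ and sets $U_k$ with $r_k=r(U_k)\to\infty$ and $\log|U_k|\le C_1r_k$. Apply Theorem \ref{general} with $K\ge4C_1/\epsilon$. Evaluating the limit that defines $v$ along $j=\lfloor Kr_k/L\rfloor$, we get
\[
v\big(N\cap B(L)\big)\le4C_1L/K\le\epsilon L .
\]
Now let $\Gamma$ be a subgroup generated by a symmetric set $T\subset B(L)$ containing $\id$. If $\Gamma$ has finite image in $G/N$, then Lemma \ref{index} gives
\[
v(T)\le\frac1{2i}\,v\big(N\cap B(4iL)\big)\le2\epsilon L .
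\]
So if $v(T)>0$ and $\epsilon<v(T)/(2L)$, the image of $\Gamma$ in $G/N$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{faber}]
Suppose the statement fails for some $K$. Then there are sets $U_k$ with $r_k=r(U_k)\to\infty$ and $V(Kr_k)>|U_k|^5$. Apply Theorem \ref{general} with $3K$ in place of $K$.

An infinite finitely generated virtually solvable group is virtually indicable: in the derived series of a solvable subgroup of finite index, the last term of finite index has infinite abelianization. Since $G$ is not virtually indicable, $G/N$ is finite.

Apply Lemma \ref{index} with $T=S$ and $L=1$, and take $j=\lfloor3Kr_k/(4i)\rfloor$. For large $k$ in the subsequence we have $2ij\ge Kr_k$, and so
\[
V(Kr_k)\le V(i)\,|U_k|^4\le|U_k|^5 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stretched} and Theorem \ref{main}]
Suppose that $\mu^{(2n)}(\id)\ge\exp(-Cn^{\alpha/(\alpha+2)})$ for infinitely many $n$. For each such $n$, Lemma \ref{set} provides a set $U$ with
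\[
\log|U|\le Cn^{\frac\alpha{\alpha+2}}+\log16,\qquad r(U)\ge c_1n^{\frac1{\alpha+2}},
\]
where $c_1>0$ does not depend on $n$. By Theorem \ref{faber}, for every $K$ and all large such $n$,
\[
c\,(Kc_1)^\alpha\,n^{\frac\alpha{\alpha+2}}\le5Cn^{\frac\alpha{\alpha+2}}+5\log16 .
\]
This is false when $K$ is large, which proves the corollary. Taking $\alpha=1$ gives Theorem \ref{main}.
\end{proof}

\section{Sharpness of the decay assumption}\label{sec:sharp}

To prove Proposition \ref{sharp} we use permutational wreath products over groups from Grigorchuk's family \cite{Gri84}. The defining sequence will have long constant stretches, along which the group resembles a product of lamplighter groups.

Let $\Omega=\{0,1\}^{\mathbb N}$. For permutations $g_0,g_1$ of $\Omega$, write $(g_0,g_1)$ for the permutation that keeps the first letter $i$ of a sequence and applies $g_i$ to the rest. Let $a$ change the first letter. For $w\in\Omega$, let $w^{(k)}=w_{k+1}w_{k+2}\cdots$, and define recursively
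\[
b=(a,b),\qquad d_w=\big(a^{w_1},d_{w^{(1)}}\big),\qquad G_w=\langle a,b,d_w\rangle .
\]
The elements $b$ and $d_w$ commute and square to the identity, and $bd_w=d_{\bar w}$, where $\bar w$ is the complementary sequence. We have $(ab)^2=(ba,ab)$. By induction, $ab$ permutes the words of any given length in a single cycle. In particular it has no periodic point in $\Omega$.

The following lemma is proved by the usual argument for branch groups \cite{Gri00}. In this section $[g,h]=ghg^{-1}h^{-1}$.

\begin{lemma}\label{branch}
If $w$ is not eventually constant, then $G_w$ is not virtually indicable.
\end{lemma}

\begin{proof}
With $d'=d_{w^{(1)}}$, the element $(ad_w)^2$ equals $(d',d')$ if $w_1=0$, and $(d'a,ad')$ if $w_1=1$. So $ad_w$ has finite order whenever $w$ contains a zero.

Write $G_k=G_{w^{(k)}}$. For $k\ge1$, name the two elements $d_{w^{(k)}}$ and $bd_{w^{(k)}}$ as $x_k$ and $y_k$, in such a way that the corresponding elements of $G_{k-1}$ are $x=(\id,x_k)$ and $y=(a,y_k)$. Both $ax_k$ and $ay_k$ have finite order. Let $H_k$ be the normal closure of $[a,x_k]=(ax_k)^2$ in $G_k$, and put $H_0=G_0$. Modulo $H_k$ the element $x_k$ is central, and $\langle a,y_k\rangle$ is finite. So $H_k$ has finite index in $G_k$. It is finitely generated and generated by elements of finite order, so $[H_k,H_k]$ also has finite index in $G_k$.

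The element $[x,aya]=(\id,[x_k,a])$ is trivial in any quotient of $G_{k-1}$ in which $a$ commutes with $x$ or with $y$. Hence it lies in $H_{k-1}$. The second coordinates of $x$, $y$ and $aya$ generate $G_k$, so $H_{k-1}\supset H_k\times H_k$. By induction,
\[
H_k^{2^k}\le G_0\le G_k\wr\Sym(2^k).
\]
Thus $G_0$ contains direct products of arbitrarily many infinite finitely generated groups, and it is not virtually abelian.

If $G_0$ were virtually indicable, it would have an infinite virtually abelian quotient. The kernel $H$ of this quotient is nontrivial, so some $g\in H$ moves a word $p$ of some length $k$. For $h,h'$ in the copy of $H_k$ supported below $p$, we have $[h,h']=[[h,g],h']\in H$. Since $G_0$ is transitive on words of length $k$, it follows that $H\supset[H_k,H_k]^{2^k}$. So $H$ has finite index, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
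Let $G_w$ act on the first coordinate of $\Omega\times\{0,1\}$. Let $o=111\cdots$, and let $u$ be the transposition of $(o,0)$ and $(o,1)$. Put
\[
\Gamma_w=\langle a,b,d_w,u\rangle,
\]
and let $\mu$ be uniform on $\{\id,a,b,d_w,u\}$. The subgroup $\langle ab,u\rangle$ is $\Z_2\wr\Z$, so $\Gamma_w$ has exponential growth. The kernel of $\Gamma_w\to G_w$ is a torsion group. By Lemma \ref{branch}, $\Gamma_w$ is therefore not virtually indicable when $w$ is not eventually constant. It remains to choose $w$.

Let $\Lambda$ be the group generated by involutions $a,b,d,u$, subject to the following relations. The elements $b,d,u$ commute with each other. For each $g\in\langle a,b\rangle\setminus\langle b\rangle$, the elements $gdg^{-1}$ and $gug^{-1}$ commute with $d$ and $u$. This is the permutational wreath product of $\Z_2^2$ with the infinite dihedral group, and it contains $\Z_2^2\wr\Z$ with index two.

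The first set of relations holds in every $\Gamma_w$. If $w$ begins with $\ell$ zeros, then $d_w$ and $u$ are supported on sequences that begin with $\ell$ ones. Each $g\in\langle a,b\rangle\setminus\langle b\rangle$ moves $o$, so any given relation from the second set holds once $\ell$ is large. Hence for each $n$ there is $\ell(n)\ge1$ with the following property: if $w$ begins with $\ell(n)$ zeros, then every word of length at most $2n$ that is trivial in $\Lambda$ is trivial in $\Gamma_w$.

Suppose $w_1,\dots,w_k$ have been chosen. The recursions above, with $u=(\id,u)$, embed $\Gamma_w$ in $\Gamma_{w^{(k)}}\wr\Sym(2^k)$. Each generator is sent to an element whose coordinates are generators or the identity, by a formula that depends only on $w_1,\dots,w_k$. The same formulas define four involutions in $\Lambda\wr\Sym(2^k)$.

The latter group contains a finite product of copies of $\Z_2^2\wr\Z$ with finite index. By \cite{PSC02} and the comparison theorems of \cite{PSC00}, every finitely supported symmetric walk on it returns at time $2n$ with probability at least $\exp(-Cn^{1/3})$, for a constant $C$ depending on the walk. Let $C_k$ be this constant for the walk driven by the identity and the four involutions.

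Choose $n>k$ with $\omega(n)\ge C_k$, and continue $w$ with $\ell(n)$ zeros followed by a one. If a word of length $2n$ is trivial in $\Lambda\wr\Sym(2^k)$, then its coordinates are words of length at most $2n$ that are trivial in $\Lambda$. So the word is trivial in $\Gamma_w$, however $w$ is continued. Thus
\[
\mu^{(2n)}(\id)\ge\exp(-C_kn^{1/3})\ge\exp\big(-\omega(n)n^{1/3}\big).
\]
Repeating this step indefinitely defines a sequence $w$ that is not eventually constant, and for which the bound holds for infinitely many $n$.
\end{proof}

\end{document}
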